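\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\fb}{\mathfrak b}

\begin{document}
\title[A Finite Criterion for Bilipschitz Equivalence]{A Finite Criterion for Bilipschitz Equivalence of Dust-like Self-similar Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A80}
\keywords{bilipschitz equivalence, self-similar set, snowflake, decidability}

\begin{abstract}
We prove that the bilipschitz class of an arbitrary dust-like self-similar set is defined by finitely many algebraic conditions on the contraction ratios. Nothing is assumed about the number of ratios or the multiplicative relations among them. It follows that for every such set there is an algorithm which recognizes the dust-like self-similar sets equivalent to it. The main tool is a convex structure on bilipschitz classes, given by products of snowflakes.
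\end{abstract}

\maketitle

\section{Introduction}

Two metric spaces $X$ and $Y$ are \emph{bilipschitz equivalent}, written $X\simeq Y$, if some bijection between them changes all distances by a bounded factor. A self-similar set is \emph{dust-like} if its first-level pieces are pairwise disjoint. The class of such a set depends only on its contraction ratios. The problem of Falconer and Marsh \cite{FM} is to say which lists of ratios give the same class.

For one fixed ratio and integer characteristic, the \textbf{rigidity theorem} of Xi and Xiong \cite{XX1} says that the dimension decides. For commensurable ratios one also needs a ring of algebraic numbers \cite{XX2,XX3}. We show that finitely many algebraic conditions suffice for \emph{arbitrary} ratios.

\subsection{A finite criterion}

Let $\Z[\R]$ be the ring of finite sums $\sum n_gx^g$ with integer coefficients and real exponents. For an additive monoid $S\subset\R$, let $\Z[S]$ consist of the sums with exponents in $S$, and $\N[S]$ of those which also have non-negative coefficients. The \emph{terms} of an element of $\N[S]$ are its exponents, counted with multiplicity.

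A dust-like set with ratios $e^{-a_1},\dots,e^{-a_m}$, $m\ge2$, is encoded by its \emph{contraction polynomial}
\[
P=x^{a_1}+\dots+x^{a_m},\qquad a_i>0 .
\]
We call the terms of $P$ its \emph{letters}, and write $S_P$ for the monoid they generate. The set is bilipschitz equivalent to a symbolic space $X_P$ (Subsection~\ref{ss:trees}). We write $P\simeq Q$ if $X_P\simeq X_Q$.

Let $S(P)$ be the monoid generated by the letters of all $R\simeq P$, and let $J(P)$ be the ideal of $\Z[S(P)]$ generated by all $1-R$ with $R\simeq P$.

A \emph{face} of a monoid $S$ is a submonoid $F$ such that $g+g'\in F$ with $g,g'\in S$ implies $g,g'\in F$. A \emph{ray} is a minimal nonzero face. A \emph{test} is a triple $(g,F,L)$, where $g\in S$, $F$ is a nonzero face and $L$ is a ray. A contraction polynomial $Q\in\N[S]$ \emph{passes} this test if $g$ belongs to the monoid
\[
N_{F,L}(Q)=S_Q+\Z(F\cap S_Q)+\Z L .
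\]

\begin{thm}\label{t:main}
Let $P$ be any contraction polynomial, $S=S(P)$ and $J=J(P)$. Then $S$ is finitely generated. There are finitely many ideals $\fb_1,\dots,\fb_r$ of $\Z[S]$ and finitely many finite lists of tests such that a contraction polynomial $Q$ satisfies $Q\simeq P$ if and only if
\begin{itemize}
\item[(C1)] $Q\in\N[S]$ and $Q\equiv1\pmod J$;
\item[(C2)] the monomials of $Q$ generate each of the rings $\Z[S]/\fb_i$;
\item[(C3)] $Q$ passes all the tests in at least one of the lists.
\end{itemize}
\end{thm}

\begin{remark}
Conditions (C2) and (C3) depend only on $S_Q$, and persist when $S_Q$ grows. So if $S_Q$ contains the letters of some $R\simeq P$, then $Q\simeq P$ is equivalent to (C1), a single equation in a finitely generated ring.
\end{remark}

\begin{example}
Suppose $R_1\simeq R_2\simeq R_3$. If $Q=R_1+R_2-R_3$ has non-negative coefficients and contains every monomial of $R_1$, then $Q\simeq R_1$. In this sense bilipschitz classes are linear.
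\end{example}

\subsection{Bilipschitz equivalence of dust-like sets}

Falconer and Marsh \cite{FM} proved the following necessary conditions. If $P\simeq Q$ and $s$ is the common dimension, then the $s$-th powers of the two lists of ratios generate the same field, and every letter of either polynomial has a positive multiple in the monoid of the other. Rao and Zhang \cite{RZ} found a further invariant, the directional growth function. For Lipschitz maps which need not be invertible, see Ruan and Xiao \cite{RX} and G\'asp\'ar \cite{G}.

Complete algebraic answers have been obtained in special families. Rao, Ruan and Wang \cite{RRW} treated two lists of full rank, two lists of length two, and the case where one list is constant. Rao and Zhang \cite{RZ} treated coplanar ratios. Xi and Xiong \cite{XX2,XX3} treated commensurable ratios. Their criterion asks that two lists generate the same ring, and it is the model for (C2).

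For general ratios, Xi and Ruan \cite{XR} and Xi \cite{Xi} showed that equivalence amounts to a common graph-directed structure. This gives no bound on the size of the graph, so it cannot be used to certify that two sets are inequivalent.

\subsection{Products of dust-like sets}

Condition (C1) has a geometric consequence of its own. Products carry the maximum metric.

\begin{thm}\label{t:product}
\textup{(a)} If $Q$ satisfies \textup{(C1)}, then $X_P\times X_Q\simeq X_P\times X_P$.

\textup{(b)} $P\simeq Q$ if and only if $S(P)=S(Q)$ and $J(P)=J(Q)$.
\end{thm}

Thus the finitely generated ring $\Z[S]/J$, together with the map from $S$ into it, is a complete invariant.

\begin{example}
Let $E$ have ratios $\frac12,\frac14$, and let $E'$ have ratios $\frac18,\frac18,\frac18,\frac18,\frac1{64}$. With $y=x^{\log2}$ we have
\[
1-4y^3-y^6=(1-y-y^2)(1+y+2y^2-y^3+y^4).
\]
Hence $E\times E'\simeq E\times E$. On the other hand $E\not\simeq E'$ by \cite{XX3}, as observed in \cite{G}. So (C1) alone does not imply equivalence.
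\end{example}

\subsection{An algorithm for every class}

Rao, Ruan and Wang \cite[Section 3]{RRW2} asked for an algorithm that decides the equivalence of two lists of ratios. We solve this problem when one list is fixed, whatever that list is.

\begin{thm}\label{t:alg}
For every dust-like self-similar set $E$ there is an algorithm which decides, from the ratios of a dust-like self-similar set $E'$, whether $E'\simeq E$.
\end{thm}

The ratios of $E'$ are given as products of rational powers of those of $E$. By \cite{FM} the answer is negative if they have no such expression. If all ratios are rational numbers, an expression can be found or excluded by factoring.

\begin{remark}
The finite data in Theorem~\ref{t:main} come from Noetherian arguments, and we do not give a procedure that computes them from $E$. So we do not obtain one algorithm for all pairs; see Section~\ref{s:open}.
\end{remark}

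The proofs rest on the following observation. Products of snowflakes make the bilipschitz classes into a convex set, in which $X_P$ and $X_Q$ are joined by a segment. A point of this segment near $X_P$ is a tree that branches according to $P$ most of the time and according to $Q$ rarely. Such rare branchings can be handled one at a time, and convexity then carries the conclusion along the whole segment.

Section 2 collects preliminaries on trees, monoids, positive polynomials and bilipschitz maps. Section 3 proves a cancellation lemma and Theorem~\ref{t:product}. Section 4 proves Theorems~\ref{t:main} and~\ref{t:alg}, and Section 5 states two open questions.

\section{Preliminaries}

\subsection{Trees and subdivisions}\label{ss:trees}

By a \emph{tree} we mean a rooted tree whose nodes carry contraction polynomials from a finite set, the children of a node being indexed by the letters of its polynomial. The \emph{depth} $|z|$ of a node is the sum of the letters on the path to $z$. The boundary $\partial T$ consists of the infinite paths. Two paths have distance $e^{-|z|}$, where $z$ is their last common node.

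If every node carries $P$, the boundary is $X_P$. Its nodes are words $w$, which determine cylinders $[w]$, and we write $x^w$ for $x^{|w|}$. The closed balls of radius $e^{-\tau}$ are the cylinders of the shortest words of depth at least $\tau$. After multiplying all letters by a large constant, which raises the metric to a power, $X_P$ is equivalent to a dust-like subset of the line. So the results quoted for Euclidean sets hold for all $X_P$.

A \emph{division into stages} of a tree is a sequence of sets of nodes, each met exactly once by every path, with consecutive sets at least one and boundedly many steps apart. The distance of two paths is comparable to $e^{-|z|}$, where $z$ is their last common node in these sets. This gives the following lemma.

\begin{lemma}\label{l:lag}
Let $T$ and $T'$ be divided into stages, and let $f:\partial T\to\partial T'$ be a bijection. Suppose that the depths of $\xi$ and $f(\xi)$ at stage $m$ differ by a bounded amount. Suppose also that, for some fixed $n_0$, the node of either path at stage $m+n_0$ determines the node of the other at stage $m$. Then $f$ is bilipschitz.
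\end{lemma}

The \emph{leaf polynomial} of a finite tree is the sum of $x^{|z|}$ over its leaves. By Lemma~\ref{l:lag}, we may replace the finite subtrees between consecutive stages by others of bounded size with the same leaf polynomials. We call this \emph{regrouping}.

Let $\mathcal A$ be a set of contraction polynomials. An \emph{$\mathcal A$-subdivision} of $U\in\N[\R]$ is obtained by finitely many steps, each of which replaces a monomial $x^g$ by $x^gA$ with $A\in\mathcal A$.

\begin{lemma}\label{l:diamond}
If $U_i$ is an $\mathcal A_i$-subdivision of $U$ for $i=1,2$, then some $\mathcal A_2$-subdivision of $U_1$ is an $\mathcal A_1$-subdivision of $U_2$.
\end{lemma}

\begin{proof}
If a monomial $x^g$ of $U$ becomes $x^gY_i$ in $U_i$, replace it by $x^gY_1Y_2$.
\end{proof}

For nonzero $U\in\N[\R]$, let $UX_P$ be a separated union of copies of $X_P$, with one copy scaled by $e^{-g}$ for each term $g$ of $U$. We call the copies \emph{sheets}. By Cooper and Pignataro \cite{CP} (see \cite[Lemma 8]{XX1}), $UX_P\simeq X_P$.

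\subsection{Weighted products}

For an ultrametric space $(X,d)$ and $\theta>0$, put $X^{[\theta]}=(X,d^{1/\theta})$. If the positive numbers $\theta_i$ have sum $1$, we regard $\prod X_i^{[\theta_i]}$ as a convex combination of the $X_i$. Its class depends only on the classes of the $X_i$. Part (b) below is the familiar fact that a congruence of a segment which identifies two points collapses its whole interior.

\begin{lemma}\label{l:convex}
\textup{(a)} Let the nodes of $T$ be coloured $1,\dots,k$, where nodes of colour $i$ carry $R_i$. Suppose that the letters of colour $i$ on the path to any node $z$ have sum $\theta_i|z|+O(1)$. Then $\partial T\simeq\prod X_{R_i}^{[\theta_i]}$. In particular, $\prod X_P^{[\theta_i]}\simeq X_P$.

\textup{(b)} If $X_P^{[1-\theta]}\times X_Q^{[\theta]}\simeq X_P$ for one $\theta\in(0,1)$, then this holds for all $\theta\in(0,1)$.
\end{lemma}

\begin{proof}
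(a) Sorting the letters of a path by colour gives a bijection onto the product. If two paths separate at $z$, their $i$-th coordinates agree to depth $\theta_i|z|-O(1)$ for every $i$. For the colour $i$ of $z$, they separate at depth $\theta_i|z|+O(1)$. So the bijection is bilipschitz. For the last statement, colour the tree of $X_P$ by always choosing a colour whose sum so far, divided by $\theta_i$, is least.

(b) Put $Z_\theta=X_P^{[1-\theta]}\times X_Q^{[\theta]}$, with $Z_0=X_P$ and $Z_1=X_Q$. By (a),
\[
Z_\alpha^{[1-\lambda]}\times Z_\beta^{[\lambda]}\simeq Z_{(1-\lambda)\alpha+\lambda\beta}.
\]
Suppose $Z_\theta\simeq Z_0$, and compare the cases $\alpha=0$ and $\alpha=\theta$. With $\beta=0$ we find $Z_\lambda\simeq Z_0$ for all $\lambda\in[0,\theta]$. With $\beta=1$ we find $Z_\lambda\simeq Z_{\theta+\lambda(1-\theta)}$. The images of $[0,\theta]$ under the iterates of $\lambda\mapsto\theta+\lambda(1-\theta)$ cover $[0,1)$.
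\end{proof}

\subsection{Faces and characters}\label{ss:faces}

Fix $P$ and a finitely generated monoid $S\supset S_P$ in which every element has a positive multiple in $S_P$. We view $\R$ as a vector space over $\Q$. The faces of $S$ are its intersections with the faces of the polyhedral cone $C=\Q_{\ge0}S$. The smallest face containing a submonoid consists of the summands of the elements of that submonoid. For each face $F$ fix a $\Q$-linear function $\phi_F$ that maps $S$ into $\N$ and whose zero set in $S$ is $F$.

A \emph{character} is a homomorphism $t$ from $(\R,+)$ to the multiplicative group $(0,\infty)$; no continuity is required. Polynomials are evaluated by $x^g\mapsto t(g)$. Let $H$ be the set of characters with $P(t)=1$. This hypersurface is dual to the growth function of \cite{RZ}. Let $\overline H$ be the set of monoid homomorphisms $t:S\to([0,\infty),\times)$ with $P(t)=1$. They take values in $[0,1]$. A ray is \emph{thin} if it contains only one letter of $P$.

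\begin{lemma}\label{l:faces}
Let $A\in\N[S]$.
\begin{itemize}
\item[(a)] Every point of $\overline H$ is a pointwise limit of points of $H$.
\item[(b)] If $a\in S$, $A=x^a$ on $H$ and $F\ne\{0\}$, then the minimum of $\phi_F$ over the terms of $A$ is $\phi_F(a)$.
\item[(c)] Let $A=1$ on $H$. Then $A$ has a term in every ray, and exactly one in every thin ray. If $A$ is a contraction polynomial, it has at least two in every other ray.
\item[(d)] Let $A$ have a term in every ray, and let $R\in\N[S]$ be a contraction polynomial. Then every sufficiently long word $w$ in the letters of $R$ satisfies $|w|-u\in S$ for some term $u$ of $A$.
\end{itemize}
\end{lemma}

\begin{proof}
A point $t\in\overline H$ is positive exactly on a nonzero face $F$. Extend $t|_F$ to a character $\tilde t$ and put
\[
t_\varepsilon(g)=\tilde t(g)\,\varepsilon^{\phi_F(g)}e^{-s_\varepsilon g},
\]
where $s_\varepsilon$ is chosen so that $t_\varepsilon\in H$. Then $s_\varepsilon\to0$ as $\varepsilon\to0$, which proves (a).

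Every nonzero face $F$ arises in this way, from a point with $t(g)=e^{-sg}$ on $F$. Here $s\ge0$, with equality exactly when $P$ has only one letter in $F$. Evaluating at this point gives (c). Since $t_\varepsilon(g)$ is comparable to $\varepsilon^{\phi_F(g)}$, we also get (b).

Part (d) is trivial if $0$ is a term of $A$. Otherwise each letter of $R$ has a positive multiple which is a sum of terms of $A$, and a long word contains some letter many times.
\end{proof}

Suppose that a contraction polynomial $Q\in\N[S]$ equals $1$ on $H$. By (c), every element of $S$ has a positive multiple in $S_Q$. Hence $S$ is a finite union of translates of $S_Q$, and the faces of $S_Q$ are the sets $F\cap S_Q$. Moreover, every non-negative homomorphism $t$ on $S_Q$ with $Q(t)=1$ extends to a point of $\overline H$. Indeed, it extends to $S$ by taking roots, and $g\mapsto t(g)e^{-sg}$ lies in $\overline H$ for some real $s$. Then $Q=1$ at this point too, so $s=0$.

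\subsection{Positive polynomials}

P\'olya's theorem \cite[Theorem 56]{HLP} says that a real form which is strictly positive on the standard simplex acquires non-negative coefficients when multiplied by a high power of the sum of the variables. We use the following standard consequence; compare Handelman \cite{Ha}.

\begin{lemma}\label{l:polya}
Let a commutative ring $\mathcal O$ be generated by $\xi_1,\dots,\xi_m$, where $\sum\xi_i=1$. Suppose that $y\in\mathcal O$ satisfies $\chi(y)>0$ for every ring homomorphism $\chi:\mathcal O\to\R$ with all $\chi(\xi_i)\ge0$. Then $y$ is a polynomial in the $\xi_i$ with non-negative integer coefficients.
\end{lemma}

\begin{proof}
Write $y=p(\xi)$, and let $q_1,\dots,q_l$ generate the ideal of relations among the $\xi_i$. For a large integer $\lambda$, the polynomial $p+\lambda\sum q_j^2$ is strictly positive on the simplex. Homogenize it using the sum of the variables, and apply P\'olya's theorem.
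\end{proof}

\subsection{Bilipschitz equivalence}

The next lemma is a form of the graph-directed description in \cite{XR,Xi}. Its proof is the measure-linearity argument of \cite{CP,FM,XR}.

\begin{lemma}\label{l:reader}
Let $R\simeq P$. To the words $w$ in the letters of $R$ one can attach nonzero polynomials $V_w\in\N[\R]$, taken from a finite set, with the following properties.
\begin{itemize}
\item[(R1)] The space $V_wX_P$ is partitioned into parts $x^vV_{wv}X_P$, one for each letter $v$ of $R$. Every sheet of a part is a cylinder of $V_wX_P$.
\item[(R2)] There is $n$ such that, for all $w$ and all words $u$ of length $n$, the part $x^uV_{wu}X_P$ lies in a single sheet of $V_wX_P$, and in a single first-level cylinder $[a]$ of that sheet. Here $a=a(w,u)$ is a letter of $P$, and $a<|u|$.
\item[(R3)] For every $t\in H$ we have $R(t)=1$, and $V_w(t)$ does not depend on $w$.
\end{itemize}
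\end{lemma}

\begin{proof}
Let $f:X_R\to X_P$ have bilipschitz constant $e^c$. The set $f([w])$ is a union of closed balls of radius $e^{-|w|-c}$. Taking these as sheets, write it as $x^wV_wX_P$. Then (R1) holds, and (R2) follows by comparing diameters.

The set $f([w])$ lies in one closed ball $[z_w]$ of radius $e^{c-|w|}$. Hence $V_w=x^{\delta_w}B_w$, where $\delta_w=|z_w|-|w|$ is bounded and $B_w$ belongs to a finite set. The differences $\delta_{wv}-\delta_w$ also belong to a finite set.

Let $t_0(g)=e^{-sg}$, where $s$ is the common dimension. The bounded quantity $V_w(t_0)$ is a weighted average of the $V_{wv}(t_0)$, and the quotients $V_{wv}(t_0)/V_w(t_0)$ take finitely many values. If $V_w(t_0)$ is close enough to its supremum, no such quotient exceeds $1$, so all equal $1$. The same then holds at all descendants of $w$. There $B_w$ determines $\delta_w$, so only finitely many $V_w$ occur. Pass to a descendant below which the set of polynomials that occur is minimal, and take it as the empty word.

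For $t\in H$ we have $V_w(t)=\sum_vt(v)V_{wv}(t)$. Choosing $w$ with $V_w(t)$ largest and smallest gives $R(t)=1$. If $V_w(t)$ is largest, it is therefore constant below $w$. By minimality every polynomial occurs below $w$, which proves (R3).
\end{proof}

We call this structure a \emph{reader} for $R$, and $w$ its \emph{position}. Put
\[
A_{w,a}=\sum_{u:\ a(w,u)=a}x^u\in\N[S_R].
\]
The family $(A_{w,a})_a$ is the \emph{substitution} at $w$. A reader has only finitely many substitutions.

Consider the cylinders $[a]$ in all sheets of $V_wX_P$, and delete the initial letter $a$. This gives a second partition of $V_wX_P$, into the parts $x^{|u|-a}V_{wu}X_P$ with $a(w,u)=a$. Again every new sheet is a cylinder, and it lies in the same old sheet as it does in (R1). By (R3),
\begin{equation}\label{e:subst}
\sum\nolimits_aA_{w,a}=R^n,\qquad A_{w,a}=x^a\ \text{ on }H .
\end{equation}
In particular, $x^{-a}A_{w,a}$ is a contraction polynomial.

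A node of a tree can \emph{act} on a reader in position $w$ in two ways. It may carry $R$, in which case its child $v$ moves the reader to $wv$. Or it may carry $x^{-a}A_{w,a}$, in which case its child $u$ moves the reader to $wu$.

\begin{lemma}\label{l:realize}
Take finitely many readers for polynomials equivalent to $P$, with repetitions allowed. Suppose that every node of $T$ acts on one of them, and that each reader is acted on with bounded gaps along every path. Then $\partial T\simeq X_P$.
\end{lemma}

\begin{proof}
For a node $z$, let $U_z$ be the product of the polynomials $V_w$ at the current positions of the readers. A sheet of $U_zX_P$ is a tuple of sheets, one for each reader. The action at $z$ partitions one factor. Applying this partition in parallel for all choices of the other sheets, we partition $U_zX_P$ among the children of $z$.

Inductively, we obtain nested sets $\Omega_z=x^{|z|}U_zX_P$ in the space $U_oX_P$ of the root. Every sheet of $\Omega_z$ is a cylinder of depth $|z|+O(1)$. After a bounded number of further steps, every reader has advanced at least as many letters as (R2) requires. Hence, for some fixed $n_0$, the set $\Omega_{z'}$ lies in one sheet of $\Omega_z$ whenever $z'$ is $n_0$ steps below $z$.

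So the sets $\Omega_z$ along a path intersect in a point, and this defines a bijection $\partial T\to U_oX_P$. Suppose two paths separate at $z$. Their images lie in one sheet belonging to the node $n_0$ steps above $z$, if there is such a node. They lie in different sheets belonging to children of $z$. Thus their distance is comparable to $e^{-|z|}$. Finally, $U_oX_P\simeq X_P$.
\end{proof}

In particular, a product of polynomials equivalent to $P$ is equivalent to $P$.

\begin{lemma}\label{l:fg}
The monoid $S(P)$ is finitely generated, and each of its elements has a positive multiple in $S_P$.
\end{lemma}

\begin{proof}
Let $s$ be the dimension, and let $\mathcal O$ be the ring generated by the numbers $e^{\pm sa}$, where $a$ runs over the letters of $P$. Let $v$ be a letter of some $R\simeq P$. By \cite{FM}, a positive multiple of $v$ lies in $S_P$, and $e^{-sv}$ lies in the fraction field of $\mathcal O$. So $e^{-sv}$ is a unit of the integral closure of $\mathcal O$.

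This integral closure is a finitely generated domain, so its unit group is finitely generated by Roquette's theorem \cite[Chapter 2, \S7]{La}. Hence $S(P)$ lies in a finitely generated group $\Gamma$. The monoid $\Gamma\cap\Q_{\ge0}S_P$ is a finite union of translates of $S_P$. By Dickson's lemma, so is $S(P)$.
\end{proof}

\section{Products of dust-like sets}

\subsection{A cancellation lemma}

The following lemma turns a linear relation into a relation between trees. The proof is a pumping argument of the kind used for vector addition systems.

\begin{lemma}\label{l:cancel}
Let $P$ and $S$ be as in Subsection~\ref{ss:faces}. Let $\cR$ be a finite set of contraction polynomials which equal $1$ on $H$ and whose letters generate $S$. Let $A,A'\in\N[S]$ equal $1$ on $H$, and suppose that
\begin{equation}\label{e:theta}
A-A'=\sum\nolimits_{R\in\cR}\Theta_R(1-R),\qquad\Theta_R\in\Z[S].
\end{equation}
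Then $A$ and $A'$ have a common $\cR$-subdivision.
\end{lemma}

\begin{proof}
Write $U\approx U'$ if $U$ and $U'$ have a common $\cR$-subdivision. By Lemma~\ref{l:diamond}, this is an equivalence relation, and it respects sums and products. Write $U\lesssim U'$ if $U+U''\approx U'$ for some $U''\in\N[\R]$. Then $x^g\lesssim1$ for every $g\in S$. Put $\Pi=\prod_{R\in\cR}R$.

\smallskip
\textbf{Step 1: auxiliary summands.} Write $\Theta_R=\Theta_R^+-\Theta_R^-$ with $\Theta_R^\pm\in\N[S]$, and let $B=\sum_R(\Theta_R^++\Theta_R^-)$. Then \eqref{e:theta} gives $A+B\approx A'+B$.

We claim that for every thin ray $L$ there is $B_L\in\N[S]$, with no term in $L$, such that $A+B_L\approx A'+B_L$. By Lemma~\ref{l:faces}(c), each $R$ has one letter $a_R$ in $L$, and $A$ and $A'$ each have one term in $L$, say $\alpha$ and $\alpha'$. Consider the graph on $L$ with edges $g\to g+a_R$. It is connected, because the $a_R$ generate $L$.

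Restricting \eqref{e:theta} to the face $L$ shows that the coefficients of the $\Theta_R$ in $L$ form an integral flow from $\alpha$ to $\alpha'$. So they are the net crossing numbers of a walk from $\alpha$ to $\alpha'$. Follow this walk, replacing $x^g$ by $x^gR$ at a forward step and $x^gR$ by $x^g$ at a backward step. Then make the replacements prescribed by the remaining coefficients, which involve no exponent in $L$. All of this is possible if $B_L$ contains enough monomials outside $L$, and it turns $A+B_L$ into $A'+B_L$.

\smallskip
\textbf{Step 2: a domination.} By Lemma~\ref{l:faces}(c),(d), there is a length such that all words $u$ of that length in $\Pi$ satisfy $x^u\lesssim A$ and $x^u\lesssim A'$. Let $K$ be the number of these words. Since $x^g\approx\sum_ux^{g+|u|}$, we have
\begin{equation}\label{e:dom}
x^g\lesssim x^{g_1}A_1+\dots+x^{g_K}A_K
\quad\text{whenever }g-g_i\in S\text{ and }A_i\in\{A,A'\}.
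\end{equation}

\smallskip
\textbf{Step 3: the exchange.} For large $n$, write $A\approx\sum_wx^wA$, where $w$ runs over the words of length $n$ in $\Pi$. We change the summands $x^wA$ into $x^wA'$ one at a time. By Step 1, this can be done provided that $x^wB$, or some $x^wB_L$, is $\lesssim$ the sum of the other summands.

We treat the constant words $w=a^n$ first. At this time, for $1\le j<n$ and a letter $b\ne a$ of $\Pi$, the summands whose words begin with $a^jb$ add up to a polynomial $\approx x^{ja+b}A$. These groups of summands are disjoint.

Suppose that $a$ is not in a thin ray. Then $Na-b\in S$ for some $N$ and some other letter $b$. Indeed, either $a$ shares a ray with another letter, or a multiple of $a$ is a sum of letters lying in rays. Thus $na-(ja+b)\in S$ for $j\le n-N$. For large $n$ there are $K$ groups for each term of $B$, and \eqref{e:dom} applies to $x^wB$.

Suppose that $a$ is in a thin ray $L$, so that $a=\sum_Ra_R$. For each term $g$ of $B_L$ there is a letter $v\notin L$ of some $R$ with $g-v\in S$. Then $b=a-a_R+v$ is another letter of $\Pi$, and $na+g-(ja+b)\in S$ for all $j<n$. For large $n$, \eqref{e:dom} applies to $x^wB_L$.

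Finally, a non-constant word $w$ has at least $n-1$ other rearrangements, all of the same depth. So for large $n$, \eqref{e:dom} applies to $x^wB$ again. We conclude that $A\approx\sum_wx^wA'\approx A'$.
\end{proof}

\subsection{Proof of Theorem \ref{t:product}}

From now on $S=S(P)$ and $J=J(P)$, and a \emph{member} is a contraction polynomial equivalent to $P$. By (R3), all members have the same set $H$, and $J$ vanishes on $H$.

\begin{proposition}\label{p:absorb}
If $Q$ satisfies \textup{(C1)}, then $X_P^{[1-\theta]}\times X_Q^{[\theta]}\simeq X_P$ for all $\theta\in(0,1)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:fg} and Hilbert's basis theorem, there is a set $\cR$ of $k<\infty$ members whose letters generate $S$ and for which the $1-R$ generate $J$. By Lemma~\ref{l:cancel}, some $\cR$-subdivision of $Q$ is an $\cR$-subdivision of $1$. So there is a finite tree $D$, with $Q$ at its root and elements of $\cR$ at its other inner nodes, which has the same leaf polynomial as a finite tree $D'$ using only $\cR$.

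Fix a large $\Lambda$ and build a tree $T$ in phases. The roots of the copies of $D$ get one colour, and the other nodes are coloured by their polynomials. In phase $m$, first attach copies of $D$ until the letters chosen at their roots have sum at least $m$. Then, for each $R\in\cR$, attach $R$-nodes until the letters of colour $R$ have sum at least $m\Lambda$. The first part of a phase has size bounded independently of $\Lambda$. So for large $\Lambda$, every $R$ is used in the second part of every phase.

By Lemma~\ref{l:convex}(a), $\partial T\simeq X_P^{[1-\theta]}\times X_Q^{[\theta]}$ for $\theta=1/(1+k\Lambda)$. Regrouping each $D$ as $D'$ gives a tree that uses only $\cR$, with every element occurring with bounded gaps. So $\partial T\simeq X_P$ by Lemma~\ref{l:realize}. Now apply Lemma~\ref{l:convex}(b).
\end{proof}

Taking $\theta=\frac12$ gives $(X_P\times X_Q)^{[1/2]}\simeq X_P\simeq(X_P\times X_P)^{[1/2]}$, which proves Theorem~\ref{t:product}(a). If $S(P)=S(Q)$ and $J(P)=J(Q)$, the proposition applies in both directions. Hence $X_P\simeq(X_P\times X_Q)^{[1/2]}\simeq X_Q$. The converse in (b) holds by definition.

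\section{The finite criterion}

Choose members $P_1,\dots,P_h$ whose letters generate $S$. Their product is a member, so we may assume that $P=P_1\cdots P_h$. If $v$ is a letter of $P_j$, then $x^vP/P_j$ is a sum of monomials of $P$, and it is congruent to $x^v$ modulo $J$. Hence
\begin{equation}\label{e:base}
\N[S]\subset\N[S_P]+J .
\end{equation}
For every member $R$, fix a reader as in Lemma~\ref{l:reader}.

A substitution $\tau=(A_a)_a$ of this reader defines an ideal
\[
\fb_\tau=J+(A_a-x^a:\ a\text{ a letter of }P)\subset\Z[S].
\]
It vanishes on $H$ by \eqref{e:subst}, and hence on $\overline H$. By \eqref{e:base},
\begin{equation}\label{e:own}
\Z[S_R]+\fb_\tau=\Z[S].
\end{equation}
The \emph{list of $R$} consists of all tests $(u,F,L)$ such that $u$ is a term of some $A_{w,a}$ and $\phi_F(u)=\phi_F(a)$. It is finite.

Let $\cR$ be a finite set of members. A \emph{profile} $\sigma$ selects one substitution $\sigma_R=(A_{R,a})_a$ for each $R\in\cR$. Put $\fb_\sigma=\sum_R\fb_{\sigma_R}$. The data of Theorem~\ref{t:main} will be the ideals $\fb_\sigma$ and the lists of the $R\in\cR$, for the set $\cR$ in the next proposition.

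\begin{proposition}\label{p:finite}
There is a finite set $\cR$ of members, containing $P_1,\dots,P_h$ and with $J$ generated by the $1-R$ for $R\in\cR$, such that every member satisfies \textup{(C2)} and \textup{(C3)}.
\end{proposition}

Fix this $\cR$. For a profile $\sigma$, let $\cR_\sigma$ consist of $\cR$ and the polynomials $x^{-a}A_{R,a}$. Write $U\Rightarrow_\sigma U'$ if some $\cR_\sigma$-subdivision of $U$ is an $\cR$-subdivision of $U'$. This relation on $\N[\R]$ respects sums and products, and it is transitive by Lemma~\ref{l:diamond}.

\begin{proposition}\label{p:hidden}
Let $Q$ satisfy \textup{(C1)--(C3)}. For every profile $\sigma$ there are contraction polynomials $Y_{\sigma,a}$, indexed by the letters $a$ of $P$, such that $1\Rightarrow_\sigma Y_{\sigma,a}$ and $\sum_ax^aY_{\sigma,a}$ is a $Q$-subdivision of $1$.
\end{proposition}

\begin{proposition}\label{p:build}
If $Q$ satisfies \textup{(C1)} and such polynomials $Y_{\sigma,a}$ exist for all $\sigma$, then $Q\simeq P$.
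\end{proposition}

\textbf{Theorem~\ref{t:main} follows from these three propositions} and Lemma~\ref{l:fg}. Members satisfy (C1) by definition and (C2), (C3) by Proposition~\ref{p:finite}. Propositions~\ref{p:hidden} and~\ref{p:build} give the converse.

\subsection{Proof of Proposition \ref{p:finite}}

We find one finite set for (C2) and one for (C3). Both arguments remain valid for any larger finite set of members.

\smallskip
\textbf{Condition (C2).} Put $\mathcal O=\Z[S]$, and consider the Noetherian space
\[
\mathcal X=\operatorname{Spec}(\mathcal O\otimes_\Z\mathcal O)\ \sqcup\ \operatorname{Spec}\bigl(\operatorname{Sym}_{\mathcal O}\Omega_{\mathcal O/\Z}\bigr).
\]
A point of the first part is a pair of homomorphisms $\chi_1,\chi_2$ from $\mathcal O$ to a field. A point of the second part is a homomorphism $\chi$ from $\mathcal O$ to a field together with a $\chi$-derivation $\partial$. For an ideal $\fb$, let $Z(\fb)$ be the closed set of points at which both maps vanish on $\fb$. Then $Z(\fb+\fb')=Z(\fb)\cap Z(\fb')$.

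Say that a point \emph{defeats} a member $Q$ if $\chi_1\ne\chi_2$ but they agree on $\Z[S_Q]$, or if $\partial\ne0$ but it vanishes on $\Z[S_Q]$. We have
\begin{equation}\label{e:defeat}
\Z[S_Q]+\fb\ne\mathcal O\iff\text{some point of }Z(\fb)\text{ defeats }Q .
\end{equation}
The implication from right to left is clear. For the other, note that $\mathcal O/\fb$ is a finite $\Z[S_Q]$-module. If it is not generated by $1$, Nakayama's lemma gives a homomorphism from $\Z[S_Q]$ to an algebraically closed field over which the fibre of $\mathcal O/\fb$ has dimension at least two. This fibre has either two points or a nonzero tangent vector.

For a member $R$, let $Z_R$ be the union of the sets $Z(\fb_\tau)$ over its finitely many substitutions. This set is closed. By \eqref{e:own} and \eqref{e:defeat}, none of its points defeats $R$. Since $\mathcal X$ is Noetherian, we can choose a finite $\cR$ with
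\[
\bigcap\nolimits_{R\in\cR}Z_R=\bigcap\nolimits_{R\simeq P}Z_R .
\]
For every profile $\sigma$ and every member $Q$ we then have $Z(\fb_\sigma)\subset Z_Q$. So no point of $Z(\fb_\sigma)$ defeats $Q$, and \eqref{e:defeat} gives (C2).

\smallskip
\textbf{Condition (C3).} Every term $u$ of a polynomial $A_{w,a}$ satisfies
\begin{equation}\label{e:cone}
u-a\in C .
\end{equation}
In rank one this follows from $u>a$. In higher rank it follows from \eqref{e:subst} and Lemma~\ref{l:faces}(b), applied to the facets of $C$.

Let $M$ be the maximum of $\phi_F(a)$ over all faces $F$ and all letters $a$ of $P$. The \emph{type} of a member $Q$ is the family of sets
\[
\{g\in N_{F,L}(Q):\ \phi_F(g)\le M\},
\]
indexed by the pairs of a face $F$ and a ray $L\subset F$.

We show that there are finitely many types. Choose $d\ge1$ with $d(\Z S\cap\Q L)\subset\Z L$ for all rays $L$. Let $a\in F$ be a letter of $P$, and use the reader of $Q$. By Lemma~\ref{l:faces}(b) and \eqref{e:cone}, some term $u\in S_Q$ of $A_{w,a}$ satisfies $u-a\in\Q L$. Then $u\in F$, and $da\in\Z(F\cap S_Q)+\Z L$. So $N_{F,L}(Q)$ is a union of cosets of the group $d\,\Z(F\cap S_P)$, which does not depend on $Q$ and has finite index in $\Z F$. The set $\{g\in S+\Z F:\phi_F(g)\le M\}$ contains only finitely many of these cosets.

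Let $\cR$ contain a member of each type. Given a member $Q$, take $R\in\cR$ of the same type and a test $(u,F,L)$ in its list, arising from a letter $a$. Let $F'$ be the smallest face containing $F$ and $L$. By \eqref{e:cone}, $\phi_{F'}(u)=\phi_{F'}(a)\le M$. Since $u\in S_R$, equality of types gives $u\in N_{F',L}(Q)$.

Every element of $F'\cap S_Q$ is a summand, in $S_Q$, of an element of $(F\cap S_Q)+(L\cap S_Q)$. It is therefore invertible in $N_{F,L}(Q)$. Hence $N_{F',L}(Q)=N_{F,L}(Q)$, and $Q$ passes the test. This proves Proposition~\ref{p:finite}.

\subsection{Proof of Proposition \ref{p:hidden}}

Fix $\sigma$ and put $\fb=\fb_\sigma$. For $U,U'\in\N[S]$, write $U\rightsquigarrow U'$ if $U\Rightarrow_\sigma U'$ and $U\equiv U'\pmod\fb$. This relation is reflexive and transitive, and respects sums and products. By definition, $x^a\rightsquigarrow A_{R,a}$.

\smallskip
\textbf{Step 1.} \emph{If $W\in\N[S]$ and $W\equiv1\pmod\fb$, then $1\rightsquigarrow W$.}

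Let $\mathcal B$ be the subring of $(\Z[S]/J)^2$ generated by the families
\[
\bigl((x^a,x^a)\bigr)_a\qquad\text{and}\qquad\bigl((A_{R,a},x^a)\bigr)_a,\quad R\in\cR .
\]
Each family has sum $1$ by \eqref{e:subst}. So the products with one factor from each family have sum $1$, and each generator is a sum of such products. Thus Lemma~\ref{l:polya} applies to these generators.

By \eqref{e:base}, $\mathcal B$ contains the diagonal. It also contains $(A_{R,a}-x^a,0)$, and hence $(W,1)$. Let $\chi:\mathcal B\to\R$ be a homomorphism which is non-negative on the generators. The kernels of the two projections have product zero, so $\chi$ factors through one of them. By \eqref{e:base}, the induced map is evaluation at a point of $\overline H$. In either case $\chi(W,1)=1$.

Therefore $(W,1)$ is a polynomial in the generators with non-negative integer coefficients. Evaluate this polynomial in $\N[S]$, in each coordinate separately. We obtain $U',U\in\N[S]$ with $U\Rightarrow_\sigma U'$, and with $U'\equiv W$ and $U\equiv1$ modulo $J$. Lemma~\ref{l:cancel} gives $1\Rightarrow_\sigma U$ and $U'\Rightarrow_\sigma W$, which completes Step 1.

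\smallskip
Now put
\[
\cG=\{g\in S:\ x^g\rightsquigarrow U\text{ for some }U\in\N[S_Q]\}.
\]
Then $\cG+S_Q\subset\cG$. Also, $g\in\cG$ whenever $x^g\rightsquigarrow U$ and all terms of $U$ lie in $\cG$. We will show that $\cG=S$. Lemma~\ref{l:polya} and the remarks after Lemma~\ref{l:faces} give the following fact:
\begin{equation}\label{e:pos}
Y\in\Z[S_Q],\ \ Y>0\text{ on }\overline H\quad\Longrightarrow\quad Y\in\N[S_Q]+(1-Q)\Z[S_Q].
\end{equation}

\smallskip
\textbf{Step 2.} \emph{If $g\in S$ lies in $S_Q+\Z L$ for every ray $L$, then $g\in\cG$.}

A ray $L$ contains all large elements of $\Z L$, so there is $s_L\in L$ with $g+s_L\in S_Q$. Add to $s_L$ a letter of $Q$ that lies in $L$. Then $D=\sum_Lx^{s_L}$ satisfies $D\le Q=1$ on $\overline H$. By Lemma~\ref{l:faces}(d), we have $Q^n=\sum_Lx^{s_L}Y_L^0$ for some $n$ and some $Y_L^0\in\N[S]$. Put $Y_L=1+(1-D)Y_L^0$. Then $Y_L\ge1$ on $\overline H$, and
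\[
\sum\nolimits_Lx^{s_L}Y_L=D+(1-D)Q^n\equiv1\pmod\fb .
\]
By (C2) and \eqref{e:pos}, each $Y_L$ is congruent modulo $\fb$ to some $Y_L'\in\N[S_Q]$. Let $W=\sum_Lx^{s_L}Y_L'$. By Step 1, $x^g\rightsquigarrow x^gW\in\N[S_Q]$.

\smallskip
\textbf{Step 3.} \emph{We have $\cG=S$.}

For a face $F$, call $g\in S$ \emph{$F$-bad} if $g+m\notin\cG$ for all $m\in F\cap S_Q$. Suppose that $\cG\ne S$. Then there is a $\{0\}$-bad element. Let $F$ be a maximal face for which an $F$-bad element exists.

We claim that $\phi_F$ is bounded on the $F$-bad elements. Suppose not, and recall that $S$ is a finite union of translates of $S_Q$. Then there are $g_0\in S$, a letter $b\notin F$ of $Q$, and $F$-bad elements of $g_0+nb+S_Q$ with $n$ arbitrarily large. Since $\cG+S_Q\subset\cG$, all $g_0+nb$ are $F$-bad. Let $F'$ be the smallest face containing $F$ and $b$. Each element of $F'\cap S_Q$ is a summand, in $S_Q$, of some $nb+m$ with $m\in F\cap S_Q$. So $g_0$ is $F'$-bad, contrary to the choice of $F$.

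Choose an $F$-bad $g$ with $\phi_F(g)$ maximal. It suffices to find $U$ with $x^g\rightsquigarrow U$ and with no $F$-bad term. For then a single $m\in F\cap S_Q$ moves all terms of $U$ into $\cG$, so that $g+m\in\cG$, a contradiction.

If $F=\{0\}$, take $U=x^gQ$ and use Step 1. Otherwise, choose $R\in\cR$ whose list $Q$ passes. Write $g=\sum v_i$, where each $v_i$ is a letter of some $P_j$. Replace $x^{v_i}$ by $x^{v_i}P/P_j$, and then replace each resulting monomial $x^a$ of $P$ by $A_{R,a}$. Multiplying, we get $x^g\rightsquigarrow U$. Every term of $U$ has the form $u=\sum u_i$, where $u_i$ is a term of some $A_{R,a_i}$ and
\[
\phi_F(u_i)\ge\phi_F(a_i)\ge\phi_F(v_i).
\]
If one of these inequalities is strict, then $u$ is not $F$-bad, by the choice of $g$. If none is strict, then $(u_i,F,L)$ is in the list of $R$ for all $i$ and all rays $L$. So $u\in N_{F,L}(Q)$ for every $L$. Hence some $m\in F\cap S_Q$ satisfies $u+m\in S_Q+\Z L$ for every $L$. By Step 2, $u$ is not $F$-bad.

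\smallskip
\textbf{Step 4.} \emph{Adjusting the sum.}

By Step 3, we have $x^a\rightsquigarrow U_a\in\N[S_Q]$ for every letter $a$ of $P$. Write $B=\sum_aU_a=1+\eta$, so that $\eta\in\fb\cap\Z[S_Q]$. Since $B=1$ on $H$, it has a term in every ray. Lemma~\ref{l:faces}(d), applied in $S_Q$, gives $Q^n=\sum_vx^vY_v$, where $v$ runs over the terms of $B$ and $Y_v\in\N[S_Q]$.

By \eqref{e:pos}, $1-\eta Y_v$ is congruent modulo $(1-Q)\Z[S_Q]$ to some $W_v\in\N[S_Q]$. Replace each $x^v$ by $x^vW_v$. By Step 1 we still have $x^a\rightsquigarrow U_a$, and now
\[
\sum\nolimits_aU_a\equiv B-\eta Q^n\equiv1\pmod{(1-Q)\Z[S_Q]}.
\]
Apply Lemma~\ref{l:cancel} to the single polynomial $Q$ and the monoid $S_Q$. After subdividing the $U_a$ by $Q$, their sum becomes a $Q$-subdivision of $1$. We may subdivide further so that all terms of $U_a$ exceed $a$. Since $1\rightsquigarrow Q$, the relations $x^a\rightsquigarrow U_a$ persist. The polynomials $Y_{\sigma,a}=x^{-a}U_a$ have positive terms and equal $1$ on $H$, so they are contraction polynomials. This proves Proposition~\ref{p:hidden}.

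\subsection{Proof of Proposition \ref{p:build}}

We construct two equivalent trees $T'$ and $T$. Lemma~\ref{l:realize} will give $\partial T'\simeq X_P$, and regrouping will give $\partial T\simeq X_Q$.

\smallskip
\textbf{Constants.} Let $k=\#\cR$, and let $p$ be the number of profiles. The relation $1\Rightarrow_\sigma Y_{\sigma,a}$ provides two finite trees with the same leaf polynomial. The first, $D_{\sigma,a}$, has $Y_{\sigma,a}$ at its root and elements of $\cR$ at its other inner nodes. The second, $D'_{\sigma,a}$, uses elements of $\cR_\sigma$. Fix a depth-preserving bijection between their leaves. Let $\ell$ bound the lengths of paths in all these trees.

Let $c$ be the largest letter occurring in $\cR$, and let $c_0$ be the smallest letter of $P$. Choose $\theta\in(0,1)$ with $2c\ell(1+p)k\theta<c_0$. By Lemma~\ref{l:convex}(a) and Proposition~\ref{p:absorb}, there is a bilipschitz bijection
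\[
\psi:\ \prod\nolimits_{R\in\cR}X_R^{[1/k]}\longrightarrow X_P^{[\theta]}\times X_Q^{[1-\theta]} .
\]
Write $\psi(y)=(\alpha,\beta)$.

Now take $\Lambda$ large. Let $y|_m$ denote the shortest prefixes of the coordinates of $y$ of depth at least $m\Lambda$. Let $(\alpha,\beta)|_m$ denote the shortest prefixes of $\alpha$ and $\beta$ of depths at least $\theta km\Lambda$ and $(1-\theta)km\Lambda$. Both describe closed balls of radius $e^{-km\Lambda}$. Hence, for large $\Lambda$,
\begin{equation}\label{e:lag}
y|_{m+1}\text{ determines }(\alpha,\beta)|_m,\qquad(\alpha,\beta)|_{m+1}\text{ determines }y|_m .
\end{equation}
The letters of $\alpha$ which occur in $(\alpha,\beta)|_m$ but not in $(\alpha,\beta)|_{m-1}$ form the $m$-th \emph{batch}. A batch has at most $K=\lceil\theta k\Lambda/c_0\rceil$ letters. By the choice of $\theta$, we may also assume that
\begin{equation}\label{e:room}
c+c\ell K(1+p)<\Lambda .
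\end{equation}

\smallskip
\textbf{The tree $T'$.} A \emph{unit} consists of one reader for each $R\in\cR$. The substitutions at their current positions form the profile of the unit. Take four \emph{banks} of $p\ell K$ units each, with all readers at the empty word. Let $\sigma_1=\sigma_2$ be their common profile.

The tree is built in phases $m=1,2,\dots$, and phase $m$ uses only the bank with number $m$ modulo $4$. Along a path, the letters chosen at the roots of the trees $D_{\sigma,a}$ are called \emph{inserted}. The other letters, sorted according to their polynomials $R\in\cR$, form a point $y$. At the end of phase $m$, exactly $y|_m$ will have been read. Phase $m$ has four steps.
\begin{enumerate}
\item If $m\ge3$, batch $m-2$ is known by \eqref{e:lag}. For each of its letters $a$ in turn, attach $D_{\sigma_{m-2},a}$. To move the readers, take $\ell$ units of profile $\sigma_{m-2}$ not yet used in this phase. Follow the corresponding path in $D'_{\sigma_{m-2},a}$, and let its $i$-th node act on the appropriate reader of the $i$-th unit.
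\item For each reader of the bank, attach one node which carries its polynomial $R$ and acts on it.
\item For each $R\in\cR$, attach $R$-nodes, acting on the first unit of the bank, until the $R$-coordinate of $y$ has been read to depth at least $m\Lambda$.
\item Choose a profile $\sigma_{m+2}$ shared by at least $\ell K$ units of the bank.
\end{enumerate}
Step (4) is possible by the pigeonhole principle. The bank is not touched again until phase $m+4$, so these units are available when step (1) needs them. By \eqref{e:room}, steps (1) and (2) do not take any coordinate of $y$ as far as depth $m\Lambda$. So the construction is consistent.

Regroup each $D_{\sigma,a}$ as $D'_{\sigma,a}$. Then every node acts on a reader, and every reader is acted on at least once in any four consecutive phases. Lemma~\ref{l:realize} gives $\partial T'\simeq X_P$.

\smallskip
\textbf{The tree $T$.} This tree reads $\alpha$, $\beta$ and the inserted letters. In phase $m$, it uses $Q$-nodes and $P$-nodes to read $\beta$ and $\alpha$ as far as $(\alpha,\beta)|_m$. Each letter $a$ of $\alpha$ is followed at once by a node carrying $Y_{\sigma_m,a}$, whose letter is the inserted letter belonging to $a$.

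Here $\sigma_m$ is the profile which $T'$ chooses for $y=\psi^{-1}(\alpha,\beta)$ and the same inserted letters. We must check that it is known in time. For $m\ge3$ it is chosen at the end of phase $m-2$ of $T'$. So it depends only on $y|_{m-2}$ and the inserted letters of the batches up to $m-4$. By \eqref{e:lag}, these are determined at the end of phase $m-1$ of $T$.

In particular, $\sigma_m$ is fixed before any $P$-node of phase $m$ is reached. Such a node and its children form a finite tree with leaf polynomial $\sum_ax^aY_{\sigma_m,a}$, which is a $Q$-subdivision of $1$. Regrouping turns $T$ into a tree with only $Q$-nodes. Hence $\partial T\simeq X_Q$.

\smallskip
\textbf{Comparison.} A path of either tree is specified by $y$ and the inserted letters, and the same sequences are allowed in both. This gives a bijection $\partial T\to\partial T'$. Take the ends of the phases as stages. By \eqref{e:lag}, the node of either path at stage $m+2$ determines the node of the other at stage $m$. In both trees, the depth at stage $m$ equals $km\Lambda$ plus the sum of the inserted letters of the first $m$ batches, up to a bounded error. Lemma~\ref{l:lag} gives $\partial T\simeq\partial T'$, so $Q\simeq P$.

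This proves Proposition~\ref{p:build}, and with it Theorem~\ref{t:main}.

\subsection{Proof of Theorem \ref{t:alg}}

The algorithm stores finitely many data: the rational relations among the letters of the polynomial of $E$, generators and a presentation of $S$, generators of $J$ and of the $\fb_i$, and the lists of tests.

Membership of a letter of $Q$ in $S$ is an integer linear feasibility problem, and so is each test. The congruence in (C1) is an ideal membership problem in a finitely presented commutative ring. Condition (C2) asks whether certain homomorphisms of such rings are surjective. Both problems are solved by Gr\"obner bases over $\Z$ \cite[Chapter 4]{AL}. By Theorem~\ref{t:main}, these computations decide whether $E'\simeq E$.

\section{Open questions}\label{s:open}

\textbf{Question 1}: Can the set $\cR$ of Proposition~\ref{p:finite}, with its substitutions, be computed from $P$?

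The monoid $S$, the ideal $J$, the ideals $\fb_\sigma$ and the lists are all explicit in terms of these data. A positive answer would therefore give a single algorithm for all pairs, and settle the problem of \cite{RRW2} in full.

\medskip

\textbf{Question 2}: Is (C3) a consequence of (C1) and (C2)?

Condition (C3) is used only in Step 3 of the proof of Proposition~\ref{p:hidden}. If it can be dropped, a list of ratios belongs to the class of $P$ exactly when it lies in $S$, sums to $1$ in one ring, and generates finitely many quotients of that ring.

\end{document}
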